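# Densest disk packings of the hyperbolic plane beyond the simplex bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** The optimal density $D(r)$ of packings of $\mathbb H^2$ by disks of radius $r$ has been known only when equilateral triangles of side $2r$ tile the plane. We prove an upper bound, computed by a nonlinear Euclidean algorithm, that is strictly below the Fejes Tóth–Böröczky bound at every other radius. It is attained at infinitely many new radii, including exponentially many in $k$ between the $k$-th and $(k+1)$-st classical ones. For all radii it determines $D(r)$ up to $O(e^{-2r})$. We also find the largest radius of a packing of $n$ equal disks on a closed hyperbolic surface of genus $g$, for every even $n$ and every $g\ge n^2/2$.

## 1. Introduction

### Previous results

Let $D(r)$ be the Bowen–Radin optimal density [BR] for disks of radius $r$ in $\mathbb H^2$. This is the largest probability that an isometry-invariant random packing covers a given point. Bowen [Bow] proved that $D(r)$ is the supremum of the densities of periodic packings, meaning those with cofinite symmetry group.

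Let $\alpha=2\arcsin\big(1/(2\cosh r)\big)$ be the angle of the equilateral triangle of side $2r$, and put $N=2\pi/\alpha$. The *simplex bound* of Fejes Tóth and Böröczky [FT, Bör] is
$$D(r)\le \frac{6(\cosh r-1)}{N-6}.$$
It is attained when $N$ is an integer, and such radii are called *tight*. To my knowledge these are the only radii at which $D(r)$ has been determined; see [BMP] for a recent account. Linear programming bounds are also available [CZ, W], but I know of no non-tight radius at which they have been shown to be sharp. Bowen and Radin proved that a periodic packing can be optimal for only countably many $r$.

The finite version of the problem asks for the largest radius $R(n,g)$ of $n$ disjoint embedded open disks on a closed orientable hyperbolic surface of genus $g$. Bavard [Ba] solved it for $n=1$. DeBlois [D1] extended this to surfaces with cusps, and in [D2] posed the problem for general $n$ as an analogue of the Tammes problem. The simplex bound gives the answer exactly when $n$ divides $12(g-1)$ [EEK, D2, G]. According to [GR], nothing is known about the extremal radius in the remaining cases.

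### A nonlinear Euclidean algorithm

A rhombus of side $2r$ with one angle $\alpha+x$ has other angle $2\alpha-Y(x)$, where
$$Y(x)=2\alpha-2\arctan\frac{\cot\frac{\alpha+x}{2}}{\cosh 2r}.$$
The function $Y$ is an increasing homeomorphism of $[0,\alpha]$.

If $r$ is tight, put $\nu(r)=N$. Otherwise let $k=\lfloor N\rfloor$ and start with
$$a=2\pi-k\alpha,\qquad b=(k+1)\alpha-2\pi,\qquad L=\frac k1,\qquad U=\frac{k+1}1 .$$
The *mediant* of $m/n$ and $m'/n'$ is $(m+m')/(n+n')$. Repeat the following.

* **(I)** If $Y(a)\le b$, replace $b$ by $b-Y(a)$ and $U$ by the mediant of $L$ and $U$. If now $b=0$, stop and put $\nu(r)=U$.
* **(II)** If $Y(a)>b$, replace $a$ by $a-Y^{-1}(b)$ and $L$ by the mediant of $L$ and $U$.

If the algorithm never stops, $\nu(r)$ is the common limit of $L$ and $U$.

With the identity in place of $Y$, this is the continued fraction algorithm and returns $N$. Lemma 2.1 shows that $\nu:(0,\infty)\to(6,\infty)$ is an increasing homeomorphism, and that $\nu(r)>N$ at every non-tight radius. Put
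$$B(r)=\frac{6(\cosh r-1)}{\nu(r)-6}.$$

### New results

**Theorem A.** *If a closed hyperbolic surface of Euler characteristic $\chi$ contains $n$ disjoint embedded open disks of radius $r$, then $6+6|\chi|/n\ge\nu(r)$. Consequently $D(r)\le B(r)$ for every $r>0$.*

For a non-integer rational with continued fraction $[k;c_1,\dots,c_m]$, write $\sigma=c_1+\dots+c_m$. Call a rational number greater than $6$ *good* if it is an integer or if $\sigma\le k/10$.

**Theorem B.** *If $\nu(r)$ is good, or if $\nu(r)=k+\frac12$ for an integer $k\geq 6$, then $D(r)=B(r)$. The optimum is attained by disks centered at the vertices of a periodic tiling by equilateral triangles and rhombi of side $2r$.*

For $k\ge20$ there are $2^{\lfloor k/10\rfloor-1}-1$ good numbers in $(k,k+1)$. The half-integer case says that, for every $k\geq6$, a tiling with one square and $k-1$ triangles at each vertex gives a densest packing. For $k=6$ we have $r\approx0.381$ and $D(r)\approx0.882$, while the simplex bound is about $0.911$.

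**Theorem C.** *Let $n$ be even and $g\ge2$. If $6+12(g-1)/n$ is good, and in particular if $g\ge n^2/2$, then*
$$R(n,g)=\nu^{-1}\Big(6+\frac{12(g-1)}n\Big).$$

For $0<t<1$, let $\varphi_0(t)$ be the output of the algorithm with $Y(x)=2x/(1+x)$, started from $a=t$, $b=1-t$, $L=0/1$, $U=1/1$. Put $\varphi_0(0)=0$.

**Theorem D.** *As $r\to\infty$ through all real values, $D(r)=B(r)-O(e^{-2r})$. With $t$ the fractional part of $N$,*
$$D(r)=\frac3\pi\left(1-\frac{2\pi-6+\varphi_0(t)-t+o(1)}{N}\right).$$

Here $N\sim\pi e^r$. The simplex bound misses the term $\varphi_0(t)-t$, which is positive on $(0,1)$.

We do not determine $D(r)$ exactly at the remaining radii. For odd $n$ we obtain only the upper bound of Theorem A. The constant $10$ is not optimized.

### Method and credit

Deforming a rhombus gives angle $x$ to one vertex and takes angle $Y(x)$ from another. Section 3 shows that every Delaunay triangulation is dominated by a system of such transfers. Section 4 shows that the algorithm produces the best transfer system. Section 5 realizes that system on surfaces.

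The use of rhombi and squares to improve the triangle bound goes back to Robinson's work on the sphere [R]. Truncating at a fixed circumradius is a classical device of Fejes Tóth. Grouping Delaunay triangles into larger cells and comparing them with half-squares is the idea of DeBlois's centered dual [D1], and inequality (7) below is a variant of his area bound. The merging process in Section 4 is that of Kruskal's algorithm.

## 2. Rhombi and the function $\nu$

Put $d=2r$ and $\kappa=(\cosh d)^{-1/2}$, so that $\cos\alpha=1/(1+\kappa^2)$. The angles $u=\alpha+x$ and $v=2\alpha-Y(x)$ of a rhombus of side $d$ satisfy
$$\tan\tfrac u2\,\tan\tfrac v2=\kappa^2=\tan\tfrac\alpha2\,\tan\alpha .$$
Hence
$$Y'(x)=\frac{\sin v}{\sin u}=\frac{\kappa^2}{\kappa^4+(1-\kappa^4)\sin^2(u/2)}.\tag{1}$$
So $Y$ is strictly concave, with $Y(0)=0$ and $Y'(0)=s_0:=2\cos\alpha>1$.

The square of side $d$ has angle $\alpha_4=2\arctan\kappa$. Its diagonal $d_*$ satisfies $\cosh(d_*/2)=1/\kappa$, or equivalently $\sinh(d_*/2)=\sqrt2\sinh r$. Put $x_*=\alpha_4-\alpha$. Then $Y'(x_*)=1$ and $x_*+Y(x_*)=\alpha$. Define
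$$f(x)=\begin{cases}Y(x)-x,&0\le x\le x_*,\\ f_*:=3\alpha-2\alpha_4,&x\ge x_*.\end{cases}$$
This function is $C^1$, concave and nondecreasing, with $f(0)=0$. In particular it is subadditive.

We will need the inequality
$$\alpha_4-\kappa\pi/2\ge f_*.\tag{2}$$
It says that $\alpha_4-\alpha-\kappa\pi/6\ge0$. As a function of $\kappa$, this expression vanishes at $0$ and $1$. Its derivative is $\frac{2}{w(w+1)}-\frac\pi6$ with $w=\sqrt{2+\kappa^2}$, so it is concave. This proves (2).

The *size* of a step of the algorithm is $\min(a,Y^{-1}(b))$. Sizes do not increase. They are at most $x_*$, since initially $a+b=x_*+Y(x_*)$. Each run of steps of one type is finite. So if the algorithm does not stop, both types occur infinitely often and $a,b\to0$.

Until the algorithm stops we have $L<\nu(r)<U$. Thus the mediants follow the Stern–Brocot path to $\nu(r)$. In particular, if $\nu(r)$ is a non-integer rational, the algorithm stops after exactly $\sigma-1$ steps. The mediant formed at step $j$ has denominator at least $j+1$.

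For $0<\alpha\le\pi/3$, take $\kappa^2=\sec\alpha-1$ and put $Y_\alpha(\xi)=Y(\alpha\xi)/\alpha$ on $[0,1]$. This family extends continuously to $Y_0(\xi)=2\xi/(1+\xi)$, and $Y_{\pi/3}$ is the identity. Let $\varphi_\alpha(t)$ be the output of the algorithm for $Y_\alpha$ started from $(t,\,1-t,\,0/1,\,1/1)$. Set $\varphi_\alpha(0)=0$ and $\varphi_\alpha(1)=1$. Then $\nu(r)=k+\varphi_\alpha(N-k)$.

**Lemma 2.1.** *The function $\varphi_\alpha(t)$ is continuous on $[0,\pi/3]\times[0,1]$. For $0<t<1$ it is strictly increasing in $t$ and strictly decreasing in $\alpha$. Consequently $\nu$ is an increasing homeomorphism onto $(6,\infty)$, and $\nu(r)>N$ unless $r$ is tight.*

*Proof.* If the algorithm does not stop, any fixed number of steps is unchanged for nearby data, and $U-L\to0$. Suppose it stops at $M$. Nearby data take the same steps before the last one. They then either stop at $M$, or leave one remainder very small and the other bounded below. In the latter case one of $L,U$ equals $M$, and a long run of steps brings the other close to $M$. The same argument applies at $t=0,1$. This proves continuity.

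Next we show that $Y_\alpha(\xi)$ strictly decreases in $\alpha$ for $0<\xi<1$. Put $h(z)=\log\tan(z/2)$ and $\psi(z)=zh'(z)$. Since $d\psi/dh=1-z\cot z$ increases on $(0,\pi)$, $\psi$ is a strictly convex function of $h$. We have $h(u)+h(v)=h(\alpha)+h(2\alpha)$ with $u,v\in(\alpha,2\alpha)$. Differentiating with $u/\alpha$ fixed gives
$$\alpha^2h'(v)\,\frac{\partial (v/\alpha)}{\partial\alpha}=\psi(\alpha)+\psi(2\alpha)-\psi(u)-\psi(v)>0 .$$
As $Y_\alpha=2-v/\alpha$, the claim follows.

Now compare distinct data with $0<t\le \tilde t<1$ and $\alpha\ge\tilde\alpha$. While the two runs take the same steps, induction shows that $\tilde a-a$ is nonnegative and nondecreasing, that $\tilde b\le b$, and that
$$Y_{\tilde\alpha}(\tilde a)-\tilde b>Y_\alpha(a)-b .$$
So the runs cannot stop together. They cannot agree forever either, since $\tilde a-a>0$ after a step (II), whereas $\tilde a$ would tend to $0$. At the first disagreement, the common mediant $M$ satisfies $\varphi_\alpha(t)\le M\le\varphi_{\tilde\alpha}(\tilde t)$, and at least one inequality is strict.

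The last assertion follows because $\varphi_{\pi/3}(t)=t$. ∎

## 3. From packings to transfers

Let $J$ be a finite set, and let $e_j$ be the standard basis vectors of $\mathbb R^J$. A *transfer of size $x\in(0,x_*]$ from $i$ to $j$* is the vector $xe_j-Y(x)e_i$. We allow $i=j$.

Call $\omega\in\mathbb R^J$ *affordable* if, coordinatewise,
$$\omega\le\alpha q+(\text{a finite sum of transfers})$$
for some $q\in\mathbb Z^J$ with coordinate sum $0$. Sums of affordable vectors are affordable. So are their images under the linear map induced by any map of index sets. We use this to pass from corners of triangles to vertices.

**Lemma 3.1.** *The following vectors are affordable:*

1. *any $\omega$ with $w\cdot\omega\le0$ for all $w\in\{1,s_0\}^J$;*
2. *$ye_j-(y+f_*)e_i$ for $y\in\mathbb R$, and $ye_j-(y+f(y))e_i$ for $y\ge0$;*
3. *any $\omega$ supported on at most $h+1$ points whose coordinate sum is at most $-hf_*$.*

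*Proof.* For the first claim, take $w=s_0$ on the positive entries and $w=1$ elsewhere. This gives $s_0\sum\omega_j^+\le\sum\omega_j^-$. Since $Y(x)\le s_0x$, the positive entries can be supplied by small transfers from the negative ones.

For the first vector in the second claim, add a multiple of $\alpha(e_j-e_i)$ to arrange $-Y(x_*)\le y\le x_*$. If $y>0$, use a transfer of size $y$ from $i$ to $j$. If $y=-Y(x)<0$, use a transfer of size $x$ from $j$ to $i$. Both suffice because $f\le f_*$. The second vector is zero, a transfer, or a case of the first.

For the third claim, fix $i$ in the support. Subtract $\omega_je_j-(\omega_j+f_*)e_i$ for every other $j$ in the support. What remains is nonpositive. ∎

Consider a packing of $n$ disks of radius $r$ on a closed hyperbolic surface, with set of centers $V$. Take the Delaunay tessellation of $V$ and cut its cells into triangles by diagonals. Loops and multiple edges are allowed. Every edge has length at least $d$. Each lifted triangle has a circumscribed disk with no lifted center in its interior (see [D1, §5]). Euler's formula gives $\sum_v\deg v=6n+6|\chi|$.

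**Proposition 3.2.** *The vector $(2\pi-\alpha\deg v)_{v\in V}$ is affordable.*

The proof occupies the rest of this section.

### Blocks and corrections

Call an edge *short* if its length $\ell$ is at most $d_*$, and *long* otherwise. For a short edge, the isosceles triangle with sides $(\ell,d,d)$ is half a rhombus. Its apex angle is $\alpha+x$ for some $x\in[0,x_*]$, and its base angles are $\alpha-\mu$, where $\mu=Y(x)/2$.

Each short edge has two sides and two ends. Match the sides bijectively with the ends. In the triangle on a given side, let $i$ be the corner at the matched end, $j$ the corner at the other end, and $p$ the opposite corner. To this side attach

* the *half-rhombus vector* $xe_p-\mu(e_i+e_j)$, and
* the *correction* $\mu(e_j-e_i)$.

Their sum is a transfer or zero. The two corrections of an edge cancel in $\mathbb R^V$.

A *block* is a maximal set of triangles connected across long edges. For a block, put
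$$\omega=\sum_{\text{corners }c}(\text{angle at }c-\alpha)\,e_c+\sum_{\text{short sides}}\text{correction}.$$
In $\mathbb R^V$ these vectors sum to $(2\pi-\alpha\deg v)_v$. It therefore suffices to show that each is affordable.

### Triangles with three short sides

Let $A=(A_1,A_2,A_3)$ be the vector of angles opposite sides $(\ell_1,\ell_2,\ell_3)\in[d,d_*]^3$. All these angles are acute, since $\cosh d_*=2\cosh d-1<\cosh^2d$.

Put $\partial_i=\sinh\ell_i\,\partial/\partial\ell_i$. The laws of cosines and sines give
$$\partial_1A_1=\frac{\sin A_1}{\sin A_2\sin A_3},\qquad \partial_1A_2=-\cot A_3,\qquad \frac{\sin(A_1+A_2)}{\sin A_3}=\frac{\cosh\ell_1+\cosh\ell_2}{1+\cosh\ell_3},$$
and the same formulas with indices permuted. Therefore
$$\partial_1\partial_2A=\frac{(-\sin A_1\cos A_2,\ -\cos A_1\sin A_2,\ \sin A_3)}{\sin A_1\sin A_2\sin^2A_3}.$$
The ratio $\sin(A_1+A_2)/\sin A_3$ is at least $1$ on the whole cube. When $\ell_3=d$ it is at least $2\cosh d/(1+\cosh d)=s_0$. So for $w\in\{1,s_0\}^3$,
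$$w\cdot\partial_1\partial_2A\le0\qquad\text{if }\ell_3=d\text{ or }w_3=\min_iw_i.\tag{3}$$

Subtract from $\omega$ the half-rhombus vectors and corrections of the three sides. The remainder is
$$E=A(\ell_1,\ell_2,\ell_3)-A(\ell_1,d,d)-A(d,\ell_2,d)-A(d,d,\ell_3)+2A(d,d,d).$$
Given $w$, relabel so that $w_1$ is minimal. In the coordinates $\log\tanh(\ell_i/2)$, the vector $E$ is the sum of the integrals of

* $\partial_2\partial_3A$ over $\{\ell_1\}\times[d,\ell_2]\times[d,\ell_3]$,
* $\partial_1\partial_2A$ over $[d,\ell_1]\times[d,\ell_2]\times\{d\}$,
* $\partial_1\partial_3A$ over $[d,\ell_1]\times\{d\}\times[d,\ell_3]$.

By (3), $w\cdot E\le0$. By Lemma 3.1(1), $E$ is affordable, and hence so is $\omega$.

### Angles in the other blocks

Every triangle in any other block has a long side. So its circumradius $R$ exceeds $R_*=d_*/2$.

For a side of length $\ell$, let $z$ be the signed distance from its midpoint to the circumcenter, positive toward the triangle. Define $\beta\in(-\pi/2,\pi/2)$ and $\gamma\in(0,\pi)$ by
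$$\tan\beta=\frac{\tanh z}{\sinh(\ell/2)},\qquad \cot\gamma=\frac{\sinh z}{\tanh(\ell/2)}.$$
Thus $\beta$ is the signed base angle of the isosceles triangle joining the side to the circumcenter. The angle $2\gamma$ is the central angle of the arc cut off by the side. The three $\gamma$'s of a triangle sum to $\pi$, and each angle of the triangle is the sum of the two adjacent $\beta$'s. Right-triangle trigonometry gives
$$\cosh R=\cosh z\cosh\tfrac\ell2,\qquad \sinh\tfrac\ell2=\sinh R\sin\gamma,\qquad \tan\beta=\frac{\cot\gamma}{\cosh R}.$$

Put $G=\beta+\kappa\gamma$. For fixed $\ell$,
$$\frac{d\beta}{dz}=\frac{\sinh(\ell/2)}{\sinh^2R},\qquad \frac{dG}{dz}=(1-\kappa\cosh R)\,\frac{\sinh(\ell/2)}{\sinh^2R}.$$
So $\beta$ increases with $z$, and $G$ is nonincreasing wherever $R\ge R_*$.

*Long edges.* The empty-circle property says that $z+z'\ge0$ for the two sides of an edge. For a long edge we have $R>R_*$ for every $z$. Also $\beta(-z)=-\beta(z)$ and $G(z)+G(-z)=\kappa\pi$. Hence the two sides satisfy
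$$\beta+\beta'\ge0,\qquad G+G'\le\kappa\pi.\tag{4}$$

*Short sides.* A side with $z\le0$ is the longest side of its triangle, so a short side in such a block has $z>0$. Let $\beta_*$ and $\gamma_*\in[\pi/4,\pi/2]$ be the values at the nonnegative height where $R=R_*$. These depend only on $\ell$. Put
$$y=2\kappa(\gamma_*-\pi/4),\qquad \eta=\alpha_4-2\beta_*-y .$$
Monotonicity in $z$ gives
$$2\beta\ge\alpha_4-y-\eta,\qquad 2G\le\alpha_4+\kappa\pi/2-\eta.\tag{5}$$

We claim that
$$\eta\ge f(y)\ge0,\qquad 2\mu\le y+\eta.\tag{6}$$
The quantities $x,y,\eta$ all vanish at $\ell=d$. We have
$$\sin\frac{\alpha+x}2=\frac{\sinh(\ell/2)}{\sinh d}=\frac{\kappa}{\sqrt{1+\kappa^2}}\,\sin\gamma_* .$$
In particular $\cos\frac{\alpha+x}2\ge\cos\gamma_*$. Differentiating gives $dx/d\gamma_*\le2\kappa$, so $x\le y$. From $\tan\beta_*=\kappa\cot\gamma_*$ and (1),
$$\frac{d\eta}{dy}=\frac1{\sin^2\gamma_*+\kappa^2\cos^2\gamma_*}-1=Y'(x)-1=f'(x)\ge f'(y).$$
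Thus $\eta\ge f(y)$. It follows that $2\mu=x+f(x)\le y+\eta$, which proves (6).

Suppose the block has $T$ triangles and $I\ge1$ long edges, hence $3T-2I$ short sides. Its total angle is $2\sum\beta=2\sum G-2\kappa\pi T$. Corrections have coordinate sum zero. So (4), (5) and then (2) give
$$\sum_c\omega_c\le-Tf_*-(2I-T)\Big(\alpha_4-\frac{\kappa\pi}2\Big)-\sum\eta\le-2If_*-\sum\eta.\tag{7}$$
Here $2I\geq T$ because every triangle has a long side.

The block has at most $T+2$ vertices, and $I\ge T-1$. Thus $2I\ge T+1$ unless $(T,I)=(2,1)$. Outside that case, Lemma 3.1(3) shows that $\omega$ is affordable in $\mathbb R^V$.

### Quadrilaterals

Let $(T,I)=(2,1)$. The block lifts to a quadrilateral with four short sides. Label its vertices $1,2,3,4$ cyclically and regard $\omega$ as a vector in $\mathbb R^4$. Put
$$E_{12}=\omega_1+\omega_2+f_*,\qquad E_{34}=\omega_3+\omega_4+f_* .$$
Sums below run over the four sides. By (7), $E_{12}+E_{34}\le-\sum\eta$.

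The vertices $3$ and $4$ carry three triangle corners in total, and $3\alpha-f_*=2\alpha_4$. The diagonal contributes nonnegatively to their angles, by (4). The correction of side $34$ cancels in $E_{34}$. Using (5) and (6), we get
$$E_{34}\ge2\beta_{34}+(\beta_{23}-\mu_{23})+(\beta_{41}-\mu_{41})-2\alpha_4\ge-\sum(y+\eta).$$
Hence $E_{12}\le\sum y$. By symmetry, $E_{34}\le\sum y$.

If $E_{12}\le0$ and $E_{34}\le0$, apply Lemma 3.1(3) to each of the two pairs. Otherwise we may assume $E=E_{12}>0$. Then
$$f(E)\le\sum f(y)\le\sum\eta .$$
Subtract from $\omega$ the affordable vector $Ee_1-(E+f(E))e_3$. This makes $E_{12}=0$ and leaves $E_{34}\le0$, which is the previous case. Proposition 3.2 is proved. ∎

## 4. The Euclidean algorithm is optimal

**Proposition 4.1.** *Let $V$ be a finite nonempty set, with integers $m_v$ and finitely many transfers such that*
$$2\pi\le m_v\alpha+\sum_{\text{transfers to }v}x-\sum_{\text{transfers from }v}Y(x)\qquad\text{for all }v\in V.\tag{8}$$
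*Then the mean of the $m_v$ is at least $\nu(r)$.*

*Proof.* If $r$ is tight, sum (8) and use $Y(x)\ge x$. Assume from now on that $r$ is not tight.

Let a parameter $\theta$ decrease from $x_*$ toward $0$, and put
$$s=Y'(\theta),\qquad c=Y(\theta)-s\theta\ge0 .$$
Then $s$ increases from $1$ toward $s_0$, and $dc/ds=-\theta$. Two kinds of event occur.

* When $\theta$ reaches the size of a transfer, that transfer changes from *pending* to *active*.
* When $\theta$ reaches the size of the next step of the algorithm, that step is performed.

Simultaneous events are handled one at a time. Only finitely many events occur above any positive value of $\theta$.

A *cluster* is a connected component of the graph on $V$ formed by the active transfers. For a cluster $C$, put
$$W(C)=\sum_{\substack{\text{pending transfers}\\ \text{from a vertex of }C}}Y(x)\ -\ s\sum_{\substack{\text{pending transfers}\\ \text{to a vertex of }C}}x .$$

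Identify a reduced fraction $m/n$ with the vector $(n,m)$. The current $L=(n_L,m_L)$ and $U=(n_U,m_U)$ form a basis of $\mathbb Z^2$. Write
$$\Big(|C|,\ \sum_{v\in C}m_v\Big)=iL+jU,\qquad i,j\in\mathbb Z.$$
Using the current $a$ and $b$, define
$$\Phi(C)=-i(sa+c)+j(b-c)+c .$$
We show that $W(C)\le\Phi(C)$ for every cluster at all times.

*At the start.* Here $C=\{v\}$, $s=1$ and $i+j=1$. So $\Phi=-ia+jb=m_v\alpha-2\pi$, and the claim is (8).

*Activating a transfer.* If the transfer joins two clusters, their union has $W=W_1+W_2-c$ and $\Phi=\Phi_1+\Phi_2-c$. If it lies within one cluster, $W$ drops by $c$ and $\Phi$ is unchanged.

*Performing a step.* The function $\Phi-c$ is linear on $\mathbb Z^2$, with value $-(sa+c)+(b-c)$ at $L+U$. In step (I) we have $\theta=a$, and this value equals $(b-Y(a))-c$. In step (II) we have $Y(\theta)=b$, and it equals $-(s(a-\theta)+c)$. In each case this is the value prescribed for the new basis vector. So $\Phi$ is unchanged.

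*Between events.* Both $W$ and $W/s$ are nonincreasing in $s$. Also
$$\frac{d\Phi}{ds}=(i+j-1)\theta-ia,\qquad s^2\frac d{ds}\Big(\frac\Phi s\Big)=(i+j-1)Y(\theta)-jb.\tag{9}$$
It suffices to show that one of these two expressions is nonnegative throughout the interval between events. On that interval one of the following holds:
$$\text{(a)}\quad Y^{-1}(b)\le\theta\le a\ \text{ and }\ n_U\ge n_L;\qquad\quad\text{(b)}\quad a\le\theta\le Y^{-1}(b)\ \text{ and }\ n_L\ge n_U .$$
Indeed, (a) holds after a step (I), and (b) holds after a step (II). Before the first step, $n_L=n_U$ and $x_*$ lies between $a$ and $Y^{-1}(b)$. We also have $in_L+jn_U=|C|>0$.

In case (a):

* If $i\le0$, then $j\ge1$, so $(i+j-1)\theta\ge i\theta\ge ia$.
* If $i\ge1$ and $j\ge0$, then $(i+j-1)Y(\theta)\ge jY(\theta)\ge jb$.
* If $j<0$, then $i+j\ge1$, so $(i+j-1)Y(\theta)\ge0\ge jb$.

In case (b):

* If $j\le0$, then $i\ge1$, so $(i+j-1)Y(\theta)\ge jY(\theta)\ge jb$.
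* If $j\ge1$ and $i\ge0$, then $(i+j-1)\theta\ge i\theta\ge ia$.
* If $i<0$, then $i+j\ge1$, so $(i+j-1)\theta\ge0\ge ia$.

In every case one expression in (9) is nonnegative. This proves $W\le\Phi$.

*Conclusion.* For small $\theta$ all transfers are active. The clusters then no longer change, and each satisfies $\Phi(C)\ge W(C)=0$.

Suppose the algorithm stops, so that eventually $b=0$, $a>0$ and $U=\nu(r)$. Letting $\theta\to0$ gives $-is_0a\ge0$. So $i\le0$, which says that the mean of $m_v$ over $C$ is at least $U$.

Suppose it does not stop. Just before a late step (II) we have $b-c=s\theta$, so
$$\Phi=-isa-(i-1)c+js\theta.$$
If $j\le0$, then $i\ge1$ and $\Phi<0$, a contradiction. So $j\ge1$, which says that the mean over $C$ exceeds $L$. Since $L\to\nu(r)$, that mean is at least $\nu(r)$.

Averaging over the clusters completes the proof. ∎

**Proof of Theorem A.** Proposition 3.2 gives (8) with $m_v=\deg v+q_v$ and $\sum q_v=0$. The mean of these integers is $6+6|\chi|/n$, and by Proposition 4.1 it is at least $\nu(r)$. So the density $n(\cosh r-1)/|\chi|$ is at most $B(r)$.

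By Bowen's theorem it remains to bound periodic packings. By Selberg's lemma, such a packing descends to a packing of $n$ disks on a finite-area surface. If the surface has cusps, fix $r'<r$ and open the cusps into very short geodesic boundary components. This preserves the area and changes the metric on a given compact set arbitrarily little. So the new surface contains $n$ disjoint embedded disks of radius $r'$.

Its double is closed and contains $2n$ such disks, so $6+6|\chi|/n\ge\nu(r')$. Now let $r'\to r$. ∎

## 5. Extremal surfaces

**Lemma 5.1.** *Suppose $\nu(r)=m_0/n_0$ in lowest terms, with $n_0>1$. Then there is a tree with $n_0$ vertices and maximum degree at most $\sigma-1$, whose edges are transfers and whose vertices have labels $m_v\in\{k,k+1\}$ summing to $m_0$, such that equality holds in (8) at every vertex.*

*Proof.* Run the algorithm while maintaining rooted trees $T_L$ and $T_U$. Their numbers of vertices and label sums are the denominators and numerators of $L$ and $U$. Equality holds in (8) except at the roots. The right side of (8) is $2\pi-a$ at the root of $T_L$ and $2\pi+b$ at the root of $T_U$.

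Start with single vertices labeled $k$ and $k+1$. At each step, join disjoint copies of the two trees by a transfer of that step's size, from the root of $T_U$ to the root of $T_L$. In step (I) the result replaces $T_U$ and keeps the root of $T_U$. In step (II) it replaces $T_L$ and keeps the root of $T_L$.

The stated properties persist, and each step raises the maximum degree by at most one. After $\sigma-1$ steps we have $b=0$, and $T_U$ is the required tree. ∎

Our surfaces will be glued from triangles with sides in $[d,d_*]$. Such a triangle is acute, and each altitude $h$ satisfies
$$\cosh h\ge\frac{\cosh d}{\cosh(d_*/2)}=\sqrt{\cosh d}\ge\cosh r .$$
So the sectors of radius $r$ at its corners lie in the triangle and do not overlap. On a hyperbolic surface triangulated in this way, the disks of radius $r$ about the vertices therefore form a packing.

All pieces below are oriented, and all side gluings reverse the boundary orientation. To *fold* a side is to glue it to itself by the reflection in its midpoint. This creates a cone point of angle $\pi$.

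**Proposition 5.2.** *Let $n$ be even, and suppose that $\nu(r)=6+12(g-1)/n$ is good. Then some closed orientable hyperbolic surface of genus $g$ has a packing by $n$ disks of radius $r$, centered at the vertices of a tiling by equilateral triangles and rhombi of side $2r$.*

*Proof.* If $\nu(r)$ is an integer, this is the known existence of an equilateral triangulation with $n$ vertices when $n\mid12(g-1)$ [EEK, D2]. So let $\nu(r)=m_0/n_0$ in lowest terms, with $n_0>1$.

Put $F=n+2g-2$, an even number. Since $(n/2)\nu(r)=3F$, the denominator $n_0$ divides $n/2$. Take $n/(2n_0)$ copies of the tree from Lemma 5.1. Connect them in a chain by extra edges between leaves, using each leaf at most once. The extra edges carry no transfer. The result is a tree $\mathcal T$ with $n/2$ vertices, maximum degree at most $\sigma$, and $\sum m_v=3F$.

Put
$$t_v=m_v-\#\{\text{transfers to }v\}-2\,\#\{\text{transfers from }v\}.$$
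Then $t_v\ge k-2\sigma\ge8\sigma$, and $\sum t_v$ is divisible by $3$. Equality in (8) reads
$$t_v\alpha+\sum_{\text{to }v}(\alpha+x)+\sum_{\text{from }v}(2\alpha-Y(x))=2\pi.\tag{10}$$

*An annulus for each edge.* For an edge $vw$ of $\mathcal T$, form a cyclic strip of triangles glued along their legs, with boundary circles labeled $v$ and $w$. Each triangle has its base on one circle and its apex on the other. Use $i$ equilateral triangles based on the $v$-circle and $j$ based on the $w$-circle, where $(i,j)$ is $(1,1)$, $(2,1)$ or $(1,2)$. The numbers of corners at $(v,w)$ are then $(3,3)$, $(5,4)$ or $(4,5)$.

If the edge is a transfer of size $x$ from $v$ to $w$, include one more triangle in the strip. It is isosceles, with legs $d$, apex angle $\alpha+x$, and base on the $v$-circle. Its base angles sum to $2\alpha-Y(x)$.

On each boundary circle, fold every side except one base of an equilateral triangle. Each circle becomes a single loop of length $d$ with a single vertex.

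Root $\mathcal T$ and choose the pairs $(i,j)$ from the leaves inward. At each non-root vertex $v$, the choice on the edge to its parent can make the number $t'_v$ of equilateral corners labeled $v$ congruent to $t_v$ modulo $3$. The congruence then holds at the root too, since both totals are divisible by $3$. As $t'_v\le5\sigma$, the integer $h_v=(t_v-t'_v)/3$ is at least $\sigma$.

*A polygon for each vertex.* Glue $h_v$ equilateral triangles into an abstract polygon with $h_v+2$ sides. Glue one side to each loop labeled $v$, and fold the remaining sides. Every side of the polygon now has its endpoints identified. So its corners and all annulus corners labeled $v$ form a single vertex. By (10), the angle there is $2\pi$.

We have built a closed, connected, oriented hyperbolic cone surface with $n/2$ vertices. It has $\frac13\sum m_v=F$ triangles. Its only singular points are the midpoints of the folded sides. Their number is positive. It is also even, because it is congruent to $3F$ modulo $2$.

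Take a double cover branched exactly over these points. It is a smooth, connected, closed, orientable hyperbolic surface, triangulated with $n$ vertices and $2F$ triangles. Its Euler characteristic is $n-F=2-2g$. Each isosceles triangle with folded base lifts to a rhombus. ∎

**Proof of Theorem C.** Theorem A and Lemma 2.1 give the upper bound, and Proposition 5.2 attains it.

Suppose $g\ge n^2/2$. The number $6+12(g-1)/n$ has integer part at least $6n$. If it is not an integer, its $\sigma$ is at most its denominator, which is at most $n/2$. So it is good. ∎

**Proof of Theorem B.** If $\nu(r)=m_0/n_0$ is good, apply Proposition 5.2 with $n=12n_0$ and $g=1+m_0-6n_0$. The lifted packing has density $B(r)$, which is optimal by Theorem A.

If $\nu(r)=k+\frac12$, the algorithm stops at its first step. So initially $a=x_*$, that is, $(k-1)\alpha+\alpha_4=2\pi$. Write $k-1=3h+j$ with $h\ge1$ and $j\in\{0,1,2\}$. Glue $h$ equilateral triangles into a polygon with $h+2\ge j+1$ sides.

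The quotient of the square by its rotation of order $4$ is a cone bounded by one loop of length $d$. The same is true of the quotient of the equilateral triangle by its rotation of order $3$. Attach one cone of the first kind and $j$ of the second to sides of the polygon, and fold the other sides.

The single vertex has angle $2\pi$, so the result is a closed hyperbolic orbifold. It is finitely covered by a surface tiled with one square and $k-1$ triangles at each vertex. Adding one diagonal to each square gives a triangulation of mean degree $k+\frac12$. So the associated packing has density $B(r)$. ∎

**Proof of Theorem D.** We may assume that $r$ is not tight and that $S=\lfloor k/10\rfloor\ge2$. Run the algorithm for at most $S-1$ steps. If it stops, then $\nu(r)$ is good and $D(r)=B(r)$.

Otherwise the current $U$ is good, and
$$0<U-\nu(r)<U-L=\frac1{n_Ln_U}\le\frac1S .$$
Take the optimal packing of radius $\nu^{-1}(U)>r$ from Theorem B, and shrink its disks to radius $r$. This gives
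$$\frac{6(\cosh r-1)}{U-6}\le D(r)\le\frac{6(\cosh r-1)}{\nu(r)-6}.$$
Since $\cosh r=N/2\pi+O(1/N)$, the two sides differ by $O(N^{-2})=O(e^{-2r})$.

By Lemma 2.1, $\varphi_\alpha\to\varphi_0$ uniformly as $\alpha\to0$. Hence $\nu(r)=N+\varphi_0(t)-t+o(1)$. Substituting this into $B(r)$ gives the stated expansion. ∎

## References

[Ba] C. Bavard, *Disques extrémaux et surfaces modulaires*, Ann. Fac. Sci. Toulouse Math. (6) 5 (1996), 191–202.

[Bör] K. Böröczky, *Packing of spheres in spaces of constant curvature*, Acta Math. Acad. Sci. Hungar. 32 (1978), 243–261.

[Bow] L. Bowen, *Periodicity and circle packings of the hyperbolic plane*, Geom. Dedicata 102 (2003), 213–236.

[BMP] L. Bowen, M. Michelen and W. Perkins, *A phase transition for the hard sphere model on the hyperbolic plane*, arXiv:2607.23873.

[BR] L. Bowen and C. Radin, *Densest packing of equal spheres in hyperbolic space*, Discrete Comput. Geom. 29 (2003), 23–39.

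[CZ] H. Cohn and Y. Zhao, *Sphere packing bounds via spherical codes*, Duke Math. J. 163 (2014), 1965–2002.

[D1] J. DeBlois, *The centered dual and the maximal injectivity radius of hyperbolic surfaces*, Geom. Topol. 19 (2015), 953–1014.

[D2] J. DeBlois, *Bounds for several-disk packings of hyperbolic surfaces*, J. Topol. Anal. 12 (2020); arXiv:1701.07770.

[EEK] A. Edmonds, J. Ewing and R. Kulkarni, *Regular tessellations of surfaces and $(p,q,2)$-triangle groups*, Ann. of Math. 116 (1982), 113–132.

[FT] L. Fejes Tóth, *Kreisausfüllungen der hyperbolischen Ebene*, Acta Math. Acad. Sci. Hungar. 4 (1953), 103–110.

[G] E. Girondo, *Extremal disc packings in compact hyperbolic surfaces*, Rev. Mat. Complut. 31 (2018).

[GR] E. Girondo and C. Reyes-Monsalve, *Extremal disc packings in compact hyperbolic surfaces of minimal genus*, arXiv:2611.15477.

[R] R. M. Robinson, *Arrangement of 24 points on a sphere*, Math. Ann. 144 (1961), 17–48.

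[W] M. Wackenhuth, *Bounds on hyperbolic sphere packings: on a conjecture by Cohn and Zhao*, arXiv:2411.07139.
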